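\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,indentfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\pa{\partial}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\vph{\varphi}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\begin{center}
{\LARGE\bf Global periodic solutions and generic blow-up\\[2mm]
for genuinely nonlinear hyperbolic systems\\[3mm] of conservation laws}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}

\begin{abstract}
Small nontrivial solutions of a genuinely nonlinear hyperbolic system blow up if the data have compact support (John), or if the data are periodic and there are at most two equations (Lax). We show that this fails for periodic data and $n\ge3$ equations. We construct strictly hyperbolic systems with $C^\infty$ flux, genuinely nonlinear in every field, which have arbitrarily small nonconstant smooth solutions periodic in space and time. By adjoining a reflected copy of the unknown, we obtain such systems with a strictly convex entropy as well. We then prove that, for Hamiltonian systems, blow-up is nevertheless generic in $C^1$. In particular, for the full Euler equations of a polytropic gas in a ring or a closed tube, the $C^1$ data of any size that give a global classical solution form a nowhere dense set.
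\end{abstract}

{\bf 2020 MR Subject Classification:}\quad 35L65, 35L60, 35B10, 35B44

\section{Introduction}

We study the system of conservation laws
\be\label{sys} \frac{\pa u}{\pa t}+\frac{\pa f(u)}{\pa x}=0, \ee
in which $u=(u_1,\cdots,u_n)^T$ takes values in an open set $\Omega\subset\R^n$ and $f\in C^\infty(\Omega;\R^n)$.

The system is assumed strictly hyperbolic: $f'(u)$ has distinct real eigenvalues $\la_j(u)$, with smooth right and left eigenvectors $r_j(u)$, $l_j(u)$ such that $l_j\cdot r_k=\delta_{jk}$. The $j$-th field is \emph{genuinely nonlinear} if
\be \nabla\la_j(u)\cdot r_j(u)\ne0. \ee
We call \eqref{sys} \emph{Hamiltonian} if
\be\label{ham} f(u)=B\nabla H(u) \ee
for a constant symmetric matrix $B$. Then $H$ is an entropy, with entropy flux $\frac12\nabla H\cdot B\nabla H$. Gas dynamics and nonlinear elasticity in Lagrangian coordinates have this form, and so does the Saint-Venant system.

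We prescribe the initial value and the simplest nonlocal boundary condition:
\be\label{ic} u(0,x)=\vph(x),\qquad u(t,0)=u(t,2\pi). \ee
Thus $x$ varies in the circle $\T=\R/2\pi\Z$.

Suppose that all fields are genuinely nonlinear. For $n\le2$, every small nonconstant periodic solution blows up in finite time (Lax \cite{Lax}), and the entropy solution then decays to its mean (Glimm and Lax \cite{GL}). For any $n$, John \cite{John} proved blow-up for small nontrivial data with compact support; see \cite{Hor,LZK} for refinements. These last proofs use the fact that waves of different families eventually separate, which never happens on a circle. This leaves the following classical question (see \cite{Majda,MRS} for the background):

\medskip
\emph{If $n\ge3$ and all fields are genuinely nonlinear, must every small nonconstant periodic solution blow up?}
\medskip

The asymptotic analysis of Majda, Rosales and Schonbek \cite{MR,MRS} and of Pego \cite{Pego} showed that resonant interactions can balance the steepening of waves. Exact periodic solutions were found by Young \cite{Young} for linearly degenerate systems, and by Temple and Young \cite{TY} for the Euler equations. In these exact solutions a linearly degenerate field carries a wave which has no tendency to steepen. In the other direction, the blow-up theorems for the full Euler equations in \cite{CYZ,CPZ} require the initial compression to exceed a threshold set by the entropy profile. As far as we know, the question above has remained open, and so has the question whether a generic periodic solution of the full Euler equations blows up. We answer the first negatively, and the second positively in the $C^1$ topology.

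Our construction borrows an idea from Li, Rao and Wang \cite{LRW}, who trace it to \cite{CBA}: a nonlocal condition on $u$ becomes a local one for the enlarged unknown $(u(t,x),u(t,L-x))$. Here the nonlocal object is an error term, known as a function of $(t,x)$, which must be turned into the gradient of a function of the state. The enlarged unknown embeds the space-time torus in the state space, and this makes the conversion possible. Doubling by reflection also carries our blow-up theorem from a ring to a closed tube.

In Section 2 we construct approximate periodic solutions, to any order, for a resonant $3\times3$ system. In Section 3 we make them exact, first for an enlarged Hamiltonian system with a strictly convex entropy (Theorem \ref{entropy}), then for every $n\ge3$ without an entropy (Theorem \ref{three}). Generic blow-up is proved in Section 4 (Theorem \ref{generic}). It is applied to gas dynamics in Section 5 and to the Saint-Venant system in Section 6.

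\section{Approximate periodic solutions of a resonant system}

For a small parameter $\mu>0$, let
\be\label{H0}
H_0(u)=\sum_{j=1}^3\Big(\frac{\la_j}2u_j^2+\frac\mu3u_j^3\Big)+2u_1u_2u_3,\qquad (\la_1,\la_2,\la_3)=\Big(1,\frac32,2\Big).
\ee
Near $u=0$, the function $H_0$ is strictly convex. The system with flux $\nabla H_0$ is strictly hyperbolic there, and all its fields are genuinely nonlinear. We use the phases
\be \theta_1=x-t,\qquad \theta_3=x-2t,\qquad \theta_2=\theta_1+\theta_3=2x-3t. \ee
Any two of them are coordinates on the torus $\T^2$ of the variable $z=(t,x)$. A function on $\T^2$ is called \emph{even} if it is invariant under $z\mapsto-z$.

In Sections 2 and 3, $O(\ep^p)$ denotes a bound in every $C^k(\T^2)$, with constants independent of $\ep$.

\begin{thm}{\bf (Approximate solutions)}\label{approx}
For small $\mu>0$ there is an even function $a=a_\mu\in C^\infty(\T)$, with $a_\mu\to\cos$ in $C^\infty$ as $\mu\to0$, which has the following property. Put $m=-1/(2\mu)$. For every $N\ge1$ and $0<\ep<1$ there are smooth even maps $u,G:\T^2\to\R^3$ such that
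\begin{align}
&u_t+(\nabla H_0(u)+G)_x=0,\label{eqG}\\
&u_j/\ep=m+a(\theta_j)+O(\ep),\qquad G=O(\ep^{N+2}).\label{size}
\end{align}
\end{thm}

\begin{proof}
Let $\{j,k,l\}=\{1,2,3\}$ and $D_j=\pa_t+\la_j\pa_x$. For $u=\ep v$, the system with $G=0$ reads
\be\label{scaled} D_jv_j+\ep\,\pa_x\mathcal N_j(v)=0,\qquad \mathcal N_j(v)=\mu v_j^2+2v_kv_l. \ee
We look for a formal solution $v=\sum_{\nu\ge0}\ep^\nu v^{(\nu)}$ with smooth even coefficients.

Let $\Pi_j$ be the orthogonal projection of $L^2(\T^2)$ onto the functions of $\theta_j$. The symbol of $D_j$ lies in $\frac{\sqrt{-1}}2\Z$, and it vanishes exactly on the Fourier modes kept by $\Pi_j$. Hence, for a smooth even $g$, the equation $D_jy=-\pa_xg$ is solvable if and only if $\Pi_jg$ is constant. In that case it has a unique solution with $\Pi_jy=0$, and this solution is smooth and even. For even functions $b,c$ on $\T$, Fourier expansion gives
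\be\label{conv} \Pi_j\big(b(\theta_k)c(\theta_l)\big)=(b*c)(\theta_j), \ee
where $b*c$ has Fourier coefficients $\hat b_p\hat c_p$. In particular $\cos*\cos=\frac12\cos$.

\emph{The leading term.} Take $v_j^{(0)}=m+a(\theta_j)$, with $a$ even and of mean zero. Since $2\mu m=-1$, \eqref{conv} shows that $\Pi_j\mathcal N_j(v^{(0)})$ is constant if and only if
\be\label{profile} -a+2\,a*a+\mu\big(a^2-\langle a^2\rangle\big)=0, \ee
where $\langle\cdot\rangle$ denotes the mean. At $\mu=0$ this is solved by $a=\cos$. The linearization there, $b\mapsto-b+4\cos*\,b$, multiplies $\cos\theta$ by $1$ and the higher harmonics by $-1$. The implicit function theorem, in the even mean-zero functions of $H^s(\T)$ for any $s\ge1$, gives a solution $a_\mu$ tending to $\cos$ in $H^s$. By local uniqueness it does not depend on $s$.

This solution is smooth. Indeed, $1-2\mu a>0$, so \eqref{profile} expresses $a$ as a smooth function of $a*a$, and $a\in H^s$ implies $a*a\in H^{2s}$.

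\emph{The higher terms.} Let $\mathcal N^{(\nu)}$ be the coefficient of $\ep^\nu$ in $\mathcal N(v)$. Suppose that $v^{(0)},\cdots,v^{(\nu-1)}$ are known and that each $\Pi_j\mathcal N_j^{(\nu-1)}$ is constant. The equation $D_jv_j^{(\nu)}=-\pa_x\mathcal N_j^{(\nu-1)}$ determines $v_j^{(\nu)}$ up to a function $b_j(\theta_j)$, which we take even and of mean zero. By \eqref{conv}, the requirement that each $\Pi_j\mathcal N_j^{(\nu)}$ be constant takes the form
\be\label{lin} (\mathcal Lb)_j:=-b_j+2\,a*(b_k+b_l)+2\mu\big(ab_j-\langle ab_j\rangle\big)=g_j, \ee
with known smooth even functions $g_j$ of mean zero.

At $\mu=0$, the operator $\mathcal L$ equals $-I$ on the harmonics of order at least $2$. On the first harmonic it is the matrix with $-1$ on the diagonal and $1$ elsewhere, whose eigenvalues are $1,-2,-2$. So $\mathcal L$ is invertible on triples of even mean-zero $H^1$ functions for small $\mu$. The solution is smooth, because \eqref{lin} shows that $(1-2\mu a)b_j$ is smooth. This completes the induction.

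Finally, take $v=\sum_{\nu=0}^N\ep^\nu v^{(\nu)}$. The left side of \eqref{scaled} then equals $\ep^{N+1}\pa_xg$, where $g$ is even and $g=O(1)$. Put $u=\ep v$ and $G=-\ep^{N+2}g$.
\end{proof}

\begin{rem}
Equation \eqref{profile} is a stationary case of the resonant interaction equations of \cite{MR}. Pego \cite{Pego} found explicit waves for the gas-dynamic version of those equations. Here all three waves steepen, and each is sustained by the other two.
\end{rem}

\section{Global periodic solutions}

We say that a system defined near $0$ has \emph{small global solutions} if it has a sequence of smooth solutions on $\R\times\T$, none of them constant in $x$, which tends to $0$ uniformly together with all derivatives. A smooth function is \emph{flat} if it vanishes to infinite order at $0$.

Throughout this section, $\mu$ is fixed and sufficiently small. We write
\be c(z)=(\cos\theta_1,\cos\theta_2,\cos\theta_3),\qquad\mbox{so that}\qquad \sin\theta_1\sin\theta_3=c_1c_3-c_2.\label{cmap} \ee

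\begin{thm}{\bf (Global solutions with a convex entropy)}\label{entropy}
For every $n\ge14$ there is a Hamiltonian system \eqref{sys}, \eqref{ham} which, in a neighbourhood of $0$, is strictly hyperbolic, is genuinely nonlinear in all fields, and has a strictly convex entropy $H$, and which has small global solutions. These solutions are also $2\pi$-periodic in $t$.
\end{thm}

\begin{proof}
It suffices to treat $n=14$, since uncoupled Burgers equations with new speeds can be added. The unknown is $W=(u,\tilde u,V)$, with $u,\tilde u\in\R^3$ and $V=(V_q^\pm)_{1\le q\le4}$. Let $B$ be the diagonal matrix equal to $1$ on $u$ and $V_q^+$, and to $-1$ on $\tilde u$ and $V_q^-$. Put
\be
H_*(W)=H_0(u)+H_0(\tilde u)+\sum_{q,\pm}h_q(V_q^\pm),\qquad h_q(s)=\frac{q+2}2s^2+\frac13s^3.
\ee
At $0$ the speeds are $\pm1,\pm\frac32,\pm2,\pm3,\pm4,\pm5,\pm6$, all fields are genuinely nonlinear, and $H_*''$ is positive definite. These properties persist near $0$ when a flat function is added to $H_*$. We construct such a function.

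\emph{Step 1: the enlarged unknown.} Take $u,G$ from Theorem \ref{approx}, with $N\ge4$. Set $L=\pi/2$ and
\be \tilde u(t,x)=u(t,L-x),\qquad \tilde G(t,x)=G(t,L-x). \ee
Then $\tilde u_t-(\nabla H_0(\tilde u)+\tilde G)_x=0$.

We claim that $(t,x)\mapsto(c(t,x),c(t,L-x))$ embeds $\T^2$ in $\R^6$. By \eqref{cmap}, $c(z')=c(z)$ if and only if $z'=\pm z$. So if $z'\ne z$ have the same image, then $z'=-z$ and $(-t,L+x)=\pm(t,L-x)$ in $\T^2$. The plus sign gives $z'=z$, and the minus sign gives $2L\in2\pi\Z$. Both are false. Next, $dc$ has rank $2$ unless two of the $\sin\theta_j$ vanish, which forces $x\in\pi\Z$. Since $x$ and $L-x$ are never both in $\pi\Z$, the claim follows.

As $a$ is $C^1$-close to $\cos$, \eqref{size} shows that $(u,\tilde u)/\ep$ converges in $C^\infty$, as $\ep\to0$, to an embedding of $\T^2$. This embedding is independent of $N$, and its image does not contain $0$.

\emph{Step 2: an exact form.} The error can be the gradient of a function along this torus only if the form
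\[ G\cdot du+\tilde G\cdot d\tilde u=:\alpha\,dx+\beta\,dt=O(\ep^{N+3}) \]
is exact. It need not be, and we use $V$ to correct it.

First, $\alpha$ and $\beta$ have mean zero on $\T^2$. Indeed, $F=\nabla H_0(u)+G$ satisfies $F_x=-u_t$, so
\[
\iint G\cdot u_x=\iint F\cdot u_x=\iint u_t\cdot u=0,\qquad
\iint G\cdot u_t=\iint F\cdot u_t=-\iint F\cdot F_x=0.
\]
The same holds for $\tilde G,\tilde u$ by a change of variables. We can therefore write
\[ \alpha=\alpha_0(x)+P_t,\qquad \beta=\beta_0(t)+Q_x, \]
where $\alpha_0,\beta_0$ have mean zero and $P,Q=O(\ep^{N+3})$ are functions on $\T^2$. With $\delta=\ep^{N/2}$, define
\begin{gather*}
(\chi_1,\chi_2,\chi_3,\chi_4)=\delta(\cos x,\sin x,\cos t,\sin t),\\
\psi_q=-\frac{P\chi_q}{2\delta^2}\quad(q=1,2),\qquad \psi_q=\frac{Q\chi_q}{2\delta^2}\quad(q=3,4),\\
\phi_q^\pm=\chi_q\pm\psi_q,\qquad V_q^\pm=\pa_x\phi_q^\pm,\qquad G_q^\pm=\mp\pa_t\phi_q^\pm-h_q'(V_q^\pm).
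\end{gather*}
Let $\mathbf W=(u,\tilde u,V)$ and $\mathbf G=(G,\tilde G,(G_q^\pm))$, both regarded as maps $\T^2\to\R^{14}$. By construction,
\be\label{eqW} \mathbf W_t+\big(B(\nabla H_*(\mathbf W)+\mathbf G)\big)_x=0,\qquad V=O(\ep^{N/2}),\qquad\mathbf G=O(\ep^{N/2}). \ee
Modulo exact forms,
\[
\sum_\pm G_q^\pm\,dV_q^\pm\equiv-2\big(\pa_t\chi_q\,d(\pa_x\psi_q)+\pa_t\psi_q\,d(\pa_x\chi_q)\big)\equiv
\begin{cases}\ \ 2\chi_q\,\pa_t\psi_q\,dx&(q=1,2),\\-2\chi_q\,\pa_x\psi_q\,dt&(q=3,4).\end{cases}
\]
The sum over $q$ of the last expression is $-P_t\,dx-Q_x\,dt$. Hence $\mathbf G\cdot d\mathbf W\equiv\alpha_0(x)\,dx+\beta_0(t)\,dt$, which is exact. So there is a function $h$ on $\T^2$, which we take of mean zero, with
\be\label{exact} \mathbf G\cdot d\mathbf W=dh,\qquad h=O(\ep^{N/2}). \ee

\emph{Step 3: the error becomes local.} By Step 1 and \eqref{eqW}, $\mathbf W/\ep$ converges in $C^\infty$ to a fixed embedding which avoids $0$. For small $\ep$ it has a tubular neighbourhood of fixed radius, contained in a fixed shell $\{C^{-1}\le|Y|\le C\}$. Let $\pi$ be the projection of this neighbourhood onto $\T^2$. Let $\zeta$ be a cut-off function supported in it and equal to $1$ near the torus. Both can be taken with all derivatives bounded uniformly for small $\ep$. Define
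\be
K(W)=\zeta(W/\ep)\,\big[h(z)+\mathbf G(z)\cdot(W-\mathbf W(z))\big],\qquad z=\pi(W/\ep).
\ee
At a point $W=\mathbf W(z)$, the terms coming from the dependence of $z$ on $W$ cancel by \eqref{exact}. Hence $\nabla K(\mathbf W)=\mathbf G$. By \eqref{eqW}, $\mathbf W$ is an exact solution of the system with Hamiltonian $H_*+K$. Moreover,
\[ \operatorname{supp}K\subset\{C^{-1}\ep\le|W|\le C\ep\},\qquad\|K\|_{C^k}\le C_{N,k}\,\ep^{N/2-k}. \]

\emph{Step 4: summation.} For $k=1,2,\cdots$, take $N=2k+2$. Choose $\ep=\ep_k$ so small that the corresponding $K_k$ and $\mathbf W_k$ have $C^k$ norms at most $2^{-k}$, and that the shells are pairwise disjoint. The series $\sum_kK_k$ converges in $C^\infty$. Its sum is flat, because each term vanishes near $0$. Near the image of $\mathbf W_k$ the sum equals $K_k$. Thus every $\mathbf W_k$ solves the system with $H=H_*+\sum_kK_k$, and by \eqref{size} it is not constant in $x$.
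\end{proof}

If no entropy is required, three equations are enough. By Lax's theorem this number is optimal.

\begin{thm}{\bf (Global solutions for three or more equations)}\label{three}
For every $n\ge3$ there is a system \eqref{sys}, strictly hyperbolic and genuinely nonlinear in all fields near $0$, which has small global solutions. These solutions are also $2\pi$-periodic in $t$.
\end{thm}

\begin{proof}
Again it suffices to treat $n=3$. We first construct a continuous linear operator $E$, from the even functions in $C^\infty(\T^2)$ to the smooth functions on $\R^3$ supported in $[-2,2]^3$, such that
\[ (Eg)\circ c=g. \]
Expand $g$ in the functions $\cos(p\theta_1+q\theta_3)$. Let $T_p,U_p$ be the Chebyshev polynomials, with $U_{-1}=0$. By \eqref{cmap},
\[ \cos(p\theta_1+q\theta_3)=T_{|p|}(c_1)T_{|q|}(c_3)-\operatorname{sgn}(pq)\,U_{|p|-1}(c_1)U_{|q|-1}(c_3)(c_1c_3-c_2). \]
On $[-1,1]^3$, each derivative of the right side grows at most polynomially in $(p,q)$. The resulting series therefore converges in $C^\infty([-1,1]^3)$ and depends continuously on $g$. We obtain $E$ by applying Seeley's extension operator \cite{Seeley} in each variable and cutting off.

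Take $u,G$ from Theorem \ref{approx}, and write $u/\ep=\mathbf m+c+g$ with $\mathbf m=(m,m,m)$. Then $g$ is even, and $g_j=a(\theta_j)-\cos\theta_j+O(\ep)$. For small $\mu$, and then small $\ep$, the map $Eg$ and its differential have norm at most $\frac12$. So
\[ \Psi(y)=\mathbf m+y+(Eg)(y) \]
is a diffeomorphism of $\R^3$, the derivatives of $\Psi^{-1}$ are bounded uniformly in $\ep$, and $u=\ep\Psi(c)$. Put
\[ K(w)=(EG)\big(\Psi^{-1}(w/\ep)\big),\qquad w\in\R^3. \]
Then $K(u)=G$, so by \eqref{eqG} $u$ is an exact solution for the flux $\nabla H_0+K$. The support of $K$ lies in $\ep(\mathbf m+[-3,3]^3)$, which does not contain $0$, and $\|K\|_{C^k}\le C_{N,k}\,\ep^{N+2-k}$. We conclude as in Step 4 above.
\end{proof}

Such systems are not isolated.

\begin{cor}
There is a $C^2$ neighbourhood of the flux $\nabla H_0$ in which the smooth fluxes having small global solutions are $C^\infty$-dense.
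\end{cor}

\begin{proof}
Let $f$ be $C^2$-close to $\nabla H_0$. After a linear change of unknown close to the identity, $f'(0)=\operatorname{diag}(\la_j)$. An arbitrarily small change of $\la_2$ gives $(p+q)\la_2=p\la_1+q\la_3$ for some positive integers $p,q$. We work on the torus of the phases
\[ \theta_1=p(x-\la_1t),\qquad\theta_3=q(x-\la_3t),\qquad\theta_2=\theta_1+\theta_3=(p+q)(x-\la_2t). \]
Functions on it are $2\pi$-periodic in $x$. The operator $D_j$ is a nonzero multiple of the derivative along the level circles of $\theta_j$, so the solvability criterion of Section 2 is unchanged.

For $v_j^{(0)}=m+a_j(\theta_j)$, this criterion reads
\[ \kappa_ja_j+\mu_ja_j^2+\Gamma_j\,a_k*a_l=\mbox{const}, \]
with $(\kappa_j,\mu_j,\Gamma_j)$ close to $(-1,\mu,2)$. Since $\mathcal L$ is invertible, this system has a solution close to $(a,a,a)$ in any prescribed $H^s$, and its linearization there is invertible. The solution is smooth for the same reason as before. The Taylor coefficients of $f$ of order at least $3$ enter only the known terms in \eqref{lin}. The proofs of Theorems \ref{approx} and \ref{three} now apply, and the flat correction can be taken as small as we please in $C^\infty$.
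\end{proof}

\begin{rem}
The solutions of Theorem \ref{entropy} are smooth and periodic in time, so they dissipate no entropy and do not decay. Hence the decay theorem of \cite{GL} does not extend to general $n$ either. Our fluxes are $C^\infty$ but not analytic. We do not know whether the quadratic flux $\nabla H_0$ itself has small global solutions.
\end{rem}

\section{Blow-up of periodic solutions is generic}

In this section one field, the $i$-th, is genuinely nonlinear. We assume that $r_i$ can be normalized on $\Omega$ so that
\be\label{W} \gamma:=\nabla\la_i\cdot r_i>0,\qquad l_i\cdot(Dr_i\,r_k)=0\quad(k\ne i). \ee
The second condition expresses the conservation of wave action for short waves.

Every Hamiltonian system with $\la_i\ne0$ admits this normalization. Indeed, $H''Bl_i=\la_il_i$, so $Bl_i$ is a nonzero multiple of $r_i$. We may then normalize by $l_i\cdot Bl_i=s=\pm1$ and $r_i=sBl_i$. This gives $l_i\cdot dr_i=\frac s2\,d(l_i\cdot Bl_i)=0$. The sign of $\gamma$ is fixed by the choice between $l_i$ and $-l_i$.

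Let $\mathcal X$ denote either $C^1(\T;\Omega)$, or its subset
\be\label{sym} \{\vph\in C^1(\T;\Omega):\ \vph(-x)=R\vph(x)\}, \ee
where $R$ is a linear involution preserving $\Omega$. In both cases $\mathcal X$ carries the $C^1$ norm. We use the following standard facts (see \cite{Douglis,LY}). Each datum has a unique maximal $C^1$ solution, which is smooth if the datum is smooth. If the solution exists on $[0,T]$, then so do the solutions with $C^1$-nearby data, and they depend continuously on the data in $C^1$.

\begin{thm}{\bf (Generic blow-up)}\label{generic}
Suppose that \eqref{W} holds, and let $\vph_*\in\mathcal X$. There is $C_*>0$ with the following property. For every $M>0$ and every small $\rho>0$, the ball of $\mathcal X$ with centre $\vph_*$ and radius $\rho$ contains a nonempty open set of data for which there is no $C^1$ solution on $[0,T]\times\T$, $T=C_*M^2/\rho$, satisfying
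\be\label{mean} \big\langle\gamma(u(t,\cdot))^{-1/2}\big\rangle<M\qquad(0\le t\le T). \ee
In particular, for every compact set $\mathcal K\subset\Omega$, the data which have a global $C^1$ solution with values in $\mathcal K$ form a nowhere dense subset of $\mathcal X$.
\end{thm}

We use John's decomposition $u_x=\sum_jw_jr_j(u)$ \cite{John}. Differentiating \eqref{sys} in $x$ gives
\be\label{john}
\pa_tw_j+\pa_x(\la_jw_j)=S_j:=-\sum_{k\ne m}(\la_k-\la_m)\,\big(l_j\cdot Dr_k\,r_m\big)\,w_kw_m,
\ee
where the sum runs over both indices. Differentiating the eigenvalue equations gives, for $k\ne i$,
\[ (\la_k-\la_i)\,l_i\cdot Dr_k\,r_i=l_i\cdot f''(r_i,r_k)=\nabla\la_i\cdot r_k. \]
Together with \eqref{W}, this yields
\be
\pa_x\la_i=\gamma w_i+\alpha,\qquad S_i=-\alpha w_i+\sigma,\qquad\alpha=\sum_{k\ne i}(\nabla\la_i\cdot r_k)w_k.
\ee
Here $\sigma$ collects the terms of $S_i$ in which $k\ne i$ and $m\ne i$.

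Let $X_j(t,\xi)$ be the $j$-characteristic issuing from $\xi$, and let $J_j=\pa_\xi X_j>0$. Along an $i$-characteristic,
\be\label{ode}
\frac d{dt}\begin{pmatrix}J_i\\J_iw_i\end{pmatrix}=\begin{pmatrix}\alpha&\gamma\\\sigma&-\alpha\end{pmatrix}\begin{pmatrix}J_i\\J_iw_i\end{pmatrix}.
\ee
The matrix has trace zero and does not involve $w_i$. The proof rests on these two facts.

\begin{lem}{\bf (A narrow compression breaks)}\label{break}
Let $\bar u$ be a smooth solution on $[0,T]\times\T$ with datum $\bar\vph$, and mark all related quantities with a bar. Suppose that $\xi_0\in\T$ and $r>0$ satisfy
\be\label{crit} r\int_0^T\frac{\gamma\big(\bar u(t,\bar X_i(t,\xi_0))\big)}{\bar J_i(t,\xi_0)^2}\,dt>1. \ee
Let $A>0$, let $\eta>0$ be sufficiently small, and put $I=[\xi_0,\xi_0+\eta]$. Then no $C^1$ datum $\vph$ satisfying
\be\label{open}
\|\vph-\bar\vph\|_{W^{1,1}}<A\eta,\qquad\int_I\big(l_i(\vph)\cdot\vph'-l_i(\bar\vph)\cdot\bar\vph'\big)\,dx<-r\eta
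\ee
has a $C^1$ solution on $[0,T]\times\T$.
\end{lem}

\begin{proof}
Suppose that such a solution $u$ exists. The conditions \eqref{open} are open in $C^1$, so we may assume that $u$ is smooth. The constants $C$ below may depend on $\bar u$, $T$ and $A$, but not on $\eta$ or $u$.

\emph{Step 1: $L^1$ estimates.} Put $z_j=w_j-\bar w_j$. As long as $u$ stays in a fixed compact neighbourhood of the range of $\bar u$, we have
\be\label{diff} |(u-\bar u)_t|+|(u-\bar u)_x|\le C(|z|+|u-\bar u|). \ee
By \eqref{john},
\[ \pa_tz_j+\pa_x(\la_j(u)z_j)=F_j:=S_j-\bar S_j-\pa_x\big((\la_j(u)-\la_j(\bar u))\bar w_j\big), \]
and
\be\label{F} |F_j|\le C\Big(|u-\bar u|+|z|+\sum_{k\ne m}|z_k||z_m|\Big). \ee
Along $j$-characteristics of $u$ we have $\frac d{dt}(J_jz_j)=J_jF_j$. Define
\[ Z(t)=\eta+\sum_j\int_\T\sup_{s\le t}|J_jz_j|(s,\xi)\,d\xi. \]
Then
\[ Z(t)\le C\eta+\sum_j\int_0^t\!\!\int_\T|F_j|\,dx\,ds,\qquad\|z(t)\|_{L^1}\le CZ(t). \]
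By \eqref{diff} and Gronwall's inequality, $\|(u-\bar u)(t)\|_{L^1}\le CZ(t)$. By \eqref{diff} again, the same bound holds in $W^{1,1}$, and hence in $L^\infty$.

Let $k\ne j$, fix $\xi$, and define $\zeta(s)$ by $X_k(s,\zeta(s))=X_j(s,\xi)$, with the characteristics lifted to $\R$. Then $J_k\zeta'=\la_j-\la_k$, which has a fixed sign and is bounded away from $0$. Also $|\zeta(s)-\xi|\le CT$. Changing variables from $s$ to $\zeta$ gives
\be\label{trans} \int_0^t|z_k|(s,X_j(s,\xi))\,ds\le CZ(t). \ee
Therefore
\be\label{inter} \int_0^t\!\!\int_\T|z_j||z_k|\,dx\,ds=\int_\T\int_0^t|J_jz_j|\,|z_k|\,ds\,d\xi\le CZ(t)^2. \ee
By \eqref{F},
\[ Z(t)\le C\eta+C\int_0^tZ(s)\,ds+CZ(t)^2. \]
For small $\eta$, a continuity argument now shows that $u$ stays in the chosen neighbourhood, and that
\be\label{Z} Z(T)\le C\eta,\qquad\|u-\bar u\|_{L^\infty}\le C\eta. \ee

\emph{Step 2: the strip issuing from $I$.} By \eqref{ode},
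\[ |\pa_tJ_i|\le C\Big(1+\sum_{k\ne i}|z_k|\Big)J_i+C|J_iz_i|. \]
Gronwall's inequality and \eqref{trans} give $\sup_tJ_i\le C(1+\sup_t|J_iz_i|)$ on each characteristic. Hence
\be\label{Jb} \int_I\sup_{t\le T}J_i\,d\xi\le C\eta. \ee
Let $\Sigma_t=X_i(t,I)$, and set
\[ d(t)=\int_IJ_i\,d\xi=|\Sigma_t|>0,\qquad e(t)=\int_IJ_iw_i\,d\xi. \]
By \eqref{Z} and Gronwall's inequality for the characteristics, $\Sigma_t$ lies within $C\eta$ of $\bar X_i(t,\xi_0)$. Let $\bar\alpha,\bar\gamma,\bar\sigma$ be the coefficients of \eqref{ode} for $\bar u$ at that point. Integrating \eqref{ode} over $I$, we get
\begin{multline*}
|d'-\bar\alpha d-\bar\gamma e|+|e'-\bar\sigma d+\bar\alpha e|\\
\le C\int_{\Sigma_t}\Big[\Big(\eta+\sum_{k\ne i}|z_k|\Big)(1+|z_i|)+\sum_{k\ne m}|z_k||z_m|\Big]dx.
\end{multline*}
By \eqref{trans}--\eqref{Jb}, the integral of the right side over $[0,T]$ is at most $C\eta^2$. The initial values are
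\[ d(0)=\eta,\qquad e(0)=\eta\,\big(\bar w_i(0,\xi_0)-r'\big)+O(\eta^2),\qquad r<r'\le C. \]

The linear system \eqref{ode} with barred coefficients has the solution $(\bar J_i,\bar J_i\bar w_i)$. Let $(d_1,e_1)$ be its solution with initial value $(0,1)$. The Wronskian of the two is $1$, since the trace vanishes. Hence $(d_1/\bar J_i)'=\bar\gamma/\bar J_i^2$, and
\[ \frac{d(T)}\eta=\bar J_i(T,\xi_0)\Big(1-r'\int_0^T\frac{\bar\gamma}{\bar J_i^2}\,dt\Big)+O(\eta). \]
By \eqref{crit} this is negative for small $\eta$, which contradicts $d(T)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $r=\rho/C_1$ and $T=2M^2/r$, where $C_1$ is a constant depending on $\vph_*$ which is fixed below. The data having a $C^1$ solution on $[0,T]$ that satisfies \eqref{mean} form an open subset of $\mathcal X$. If this set misses the ball of radius $\rho/2$ about $\vph_*$, there is nothing to prove. Otherwise it contains a smooth datum $\bar\vph$ in that ball. Let $\bar u$ be its solution.

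At each time $dx=\bar J_i\,d\xi$, so H\"older's inequality gives
\[
2\pi=\int_\T d\xi\le\Big(\int_\T\bar\gamma\,\bar J_i^{-2}\,d\xi\Big)^{1/3}\Big(\int_\T\bar\gamma^{-1/2}\,dx\Big)^{2/3}.
\]
By \eqref{mean}, the mean of $\bar\gamma\bar J_i^{-2}$ with respect to $\xi$ is at least $M^{-2}$. Integrating in time, we find $\xi_0\notin\pi\Z$ for which \eqref{crit} holds.

Fix $\chi\in C_c^\infty((-1,2))$ with $\chi(s)=s$ on $[0,1]$, and put
\be\label{bump} \psi(x)=-2r\eta\,\chi\Big(\frac{x-\xi_0}\eta\Big)\,r_i(\bar\vph(x)). \ee
Take $\vph=\bar\vph+\psi$. In the case \eqref{sym}, add also the mirror image $R\psi(-x)$, whose support misses $I$ for small $\eta$. Then:
\begin{itemize}
\item $\|\vph-\bar\vph\|_{W^{1,1}}=O(\eta)$;
\item the integral in \eqref{open} equals $-2r\eta+O(\eta^2)$;
\item $\|\vph-\bar\vph\|_{C^1}\le C_2r+O(\eta)$, where $C_2$ depends only on $\chi$, $R$ and the size of $r_i$ near the range of $\vph_*$.
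\end{itemize}
Choose $C_1=4C_2$. For a suitable $A$ and small $\eta$, the data in the ball of radius $\rho$ which satisfy \eqref{open} then form a nonempty open set. By Lemma \ref{break}, none of them has a $C^1$ solution on $[0,T]$.

The last assertion follows by taking $M>\max_{\mathcal K}\gamma^{-1/2}$.
\end{proof}

\begin{rem}
The estimates \eqref{trans}--\eqref{inter} adapt those of John \cite{John}, H\"ormander \cite{Hor} and Schatzman \cite{Sch} to the difference of two solutions. Averaging over all characteristics to find one that focuses is in the spirit of Hopf's argument on conjugate points \cite{Hopf}.
\end{rem}

\begin{rem}
Theorem \ref{generic} applies to the system of Theorem \ref{entropy}. So its periodic solutions are limits in $C^1$ of data whose solutions blow up, and the word ``generic'' cannot be replaced by ``every nonconstant''. The perturbation \eqref{bump} is not small in $C^2$. We make no claim about genericity in smoother topologies.
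\end{rem}

\section{Application 1---Gas dynamics}

In Lagrangian coordinates, a polytropic gas with specific volume $\tau>0$, velocity $v$ and entropy $S$ obeys
\be\label{euler} \tau_t-v_x=0,\qquad v_t+p_x=0,\qquad S_t=0,\qquad p=e^S\tau^{-\kappa}. \ee

We consider it in a ring, $x\in\T$, and in a closed tube, $x\in[0,\pi]$ with $v(t,0)=v(t,\pi)=0$. For the tube, the data are $C^1$ and satisfy $v=\tau_x=S_x=0$ at both ends. These are the usual conditions of $C^1$ compatibility, together with $S_x=0$ at the walls. A $C^1$ solution then keeps these boundary values, because $p_x=-v_t=0$ at the walls. Adjoining its reflected copy, we obtain a $C^1$ solution on $\T$ with datum in \eqref{sym}, where $R(\tau,v,S)=(\tau,-v,S)$.

For \eqref{euler} the condition \eqref{mean} holds automatically, so no assumption on the range of the solution is needed.

\begin{thm}{\bf (Generic blow-up for the Euler equations)}\label{gas}
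Let $1\le\kappa\le3$. In the ring, and in the closed tube, the $C^1$ data for which \eqref{euler} has a global $C^1$ solution form a nowhere dense set. More precisely, for each datum $\vph_*$ there is $C>0$ such that every ball of small radius $\rho$ about $\vph_*$ contains a nonempty open set of data whose life span is at most $C/\rho$. The same is true if the entropy is kept equal to any given smooth profile on $\T$ (even in $x$, for the tube) and only $(\tau,v)$ is varied.
\end{thm}

\begin{proof}
The speeds are $0$ and $\pm c$, with $c=\sqrt{-p_\tau}$. For the speed $c$, take
\[ r=\frac{(-1,\,c,\,0)}{\sqrt{2c}},\qquad l=\frac{(-c,\,1,\,p_S/c)}{\sqrt{2c}}. \]
Then $l\cdot r=1$ and $l\cdot dr=0$. Also
\[ \gamma=-\frac{c_\tau}{\sqrt{2c}}=C_\kappa\,e^{S/4}\tau^{-(\kappa+5)/4}>0, \]
so \eqref{W} holds. Since $(\kappa+5)/8\le1$, Jensen's inequality gives
\[ \langle\gamma^{-1/2}\rangle\le C\,e^{\max|S|/8}\,\langle\tau\rangle^{(\kappa+5)/8}. \]
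The right side does not depend on time. So \eqref{mean} holds, with a single $M$, for all solutions with data near $\vph_*$, and Theorem \ref{generic} applies.

The perturbation \eqref{bump} does not change $S$. Hence the same proof works among the data with a given smooth entropy profile.
\end{proof}

\begin{rem}
Theorem \ref{gas} requires neither small amplitude nor the strong compression assumed in \cite{CYZ,CPZ}. It shows that every global $C^1$ solution in the ring is destroyed by arbitrarily small $C^1$ perturbations of its datum. This includes the states at rest with nonconstant entropy, and any periodic sound wave of the kind constructed in \cite{TY} whose entropy profile is $C^1$. Entropy profiles with jumps are not covered.
\end{rem}

\section{Application 2---Saint-Venant system}

For a canal of unit width over a bed of altitude $Y(x)$, the depth $A>0$ and the velocity $V$ satisfy
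\be\label{sv} A_t+(AV)_x=0,\qquad V_t+\Big(\frac12V^2+g(A+Y)\Big)_x=0. \ee
We take the canal to be a loop, $x\in\T$, and work in the subcritical region $V^2<gA$.

\begin{thm}{\bf (Generic blow-up in a loop)}
Let $Y\in C^\infty(\T)$, and let $\mathcal K$ be a compact subset of the subcritical region. The subcritical $C^1$ data for which \eqref{sv} has a global $C^1$ solution with values in $\mathcal K$ form a nowhere dense set.
\end{thm}

\begin{proof}
Adjoin the equation $Y_t=0$. The resulting system for $(A,V,Y)$ has the form \eqref{ham}, with
\[ H=\frac12AV^2+\frac12gA^2+gAY,\qquad B=\begin{pmatrix}0&1&0\\1&0&0\\0&0&0\end{pmatrix}. \]
Its speeds $V-\sqrt{gA}<0<V+\sqrt{gA}$ and $0$ are distinct. The positive speed has the eigenvector $(\sqrt{A/g},1,0)$, along which its derivative is $\frac32$. So \eqref{W} holds. The perturbation \eqref{bump} does not change $Y$, and the proof of Theorem \ref{generic} applies with $Y$ fixed.
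\end{proof}

\end{document}
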